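\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Ovoids of $Q(4,q)$]{Every ovoid of $Q(4,q)$ in characteristic $p\ge47$
is an elliptic quadric or a Kantor ovoid}
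\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Since Kantor's work of 1982, the only known ovoids of the parabolic quadric
$Q(4,q)$ in characteristic $p>3$ have been the elliptic quadrics and the Kantor
ovoids. Ball, Govaerts and Storme showed in 2006 that there are no others when
$q$ is prime. We prove that there are no others when $q$ is \emph{any} power of
a prime $p\ge47$. Equivalently, we classify the symplectic spreads of
$\mathrm{PG}(3,q)$ in these characteristics.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of an odd prime $p$, and let $Q(4,q)$ be the quadric
$X_0X_4+X_1X_3=X_2^2$ of $\PG(4,q)$. An \emph{ovoid} of $Q(4,q)$ is a set of its
points meeting each of its lines exactly once. It has $q^2+1$ points, and under
the Klein correspondence it becomes a symplectic spread of $\PG(3,q)$. For a
nonsquare $m$ and an automorphism $\sigma$ of $\F_q$, the set
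\begin{equation}
 \{(1,\,a,\,c,\,ma^\sigma,\,c^2-ma^{\sigma+1}):a,c\in\F_q\}\cup\{(0,0,0,0,1)\}
 \label{eq:kantor}
\end{equation}
is an ovoid. It is an elliptic quadric when $\sigma=1$, and otherwise it is
called a \emph{Kantor ovoid} \cite{Kantor}. All other known ovoids of odd order
have $p=3$ \cite{Kantor,PenttilaWilliams,ThasPayne}; see \cite{BallZieve} for a
table. The question we address is whether \eqref{eq:kantor} accounts for all
ovoids in larger characteristic.

Ball \cite{Ball} proved that an ovoid meets every elliptic quadric in $1$ modulo
$p$ points, and Ball, Govaerts and Storme \cite{BGS} deduced that all ovoids of
$Q(4,p)$ are elliptic quadrics. For proper prime powers, the general results
have needed an extra hypothesis. Bartoli and Durante \cite{BartoliDurante}
treated ovoids whose defining polynomial has degree at most a small power of
$q$. Translation ovoids are equivalent to semifield flocks \cite{Lunardon}, and
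Ball, Blokhuis and Lavrauw \cite{BBL} classified those over $\F_{s^h}$ with
kernel $\F_s$ when $s\ge4h^2-8h+2$.

The problem is closely tied to sharply transitive subsets of $\SL(2,q)$, which
represent the maximal partial ovoids of size $q^2-1$. De Beule and G\'acs
\cite{DeBeuleGacs} excluded these for proper prime powers, and Bamberg and
Mattheus \cite{BambergMattheus} recently excluded them for primes $q\ge13$.
Partial ovoids of size $q^2$ always extend \cite[2.7.1]{PayneThas}. So for odd
$q\ge13$ every partial ovoid with at least $q^2-1$ points lies in an ovoid, and
what is left is to determine the ovoids themselves. We do this in all but
finitely many characteristics, with no condition on the ovoid or on the degree
of $\F_q$ over $\F_p$.

\begin{Theorem}\label{maintheorem}
Let $q$ be a power of a prime $p\ge47$. Then every ovoid of $Q(4,q)$ is an
elliptic quadric or a Kantor ovoid.
\end{Theorem}

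Thus, for such $q$, every symplectic spread of $\PG(3,q)$ is regular or is one of
Kantor's semifield spreads, every semifield flock is linear or of Kantor--Knuth
type, and every partial ovoid of $Q(4,q)$ with at least $q^2-1$ points is
equivalent to a subset of \eqref{eq:kantor}.

We regard the spread as a divisor on a Deligne--Lusztig surface of $\Sp(4,q)$.
An unstable vector bundle then shows that it is governed by a polynomial map of
degree $O(q/p^2)$. By repeated differentiation we separate the Frobenius powers
occurring in this map, and find that almost all of the ovoid is cut out by a
linear set. A single instance of Hermite's criterion determines that linear set.
Chern class inequalities were applied to disjoint lines on complex surfaces by
Miyaoka \cite{Miyaoka}. The general plan of extracting a maximal $p$-power root,
differentiating, and arriving at a linear set comes from the theory of
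directions and blocking sets \cite{BBBSS,Sziklai}.

\subsection*{Declaration of the use of AI}
This paper, including its proofs, was produced by an AI model. No step depends
on a computer calculation.

\section{Spreads and an unstable vector bundle}\label{sec:bundle}

From now on $p\ge47$, and $k$ is the algebraic closure of $\F_q$.
\emph{Rational} means defined over $\F_q$. For a power $m$ of $p$, we write
$v^{(m)}$ for the result of raising all coordinates of $v$ to the $m$th power.
A vector of polynomials is \emph{primitive} if its coordinates have no common
factor.

Let $V=k^4$ carry the standard symplectic form $\omega$, and let $W$ be the
$5$-dimensional space of self-adjoint endomorphisms of $V$ of trace zero. The
rule $J^2=Q(J)I$ defines a nondegenerate quadratic form $Q$ on $W$, with polar
form $B$. Its quadric $\cQ$ has $Q(4,q)$ as its set of rational points. We use
the following standard features of this model.

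\begin{enumerate}
\item[(W1)] Each eigenspace of a nonzero $J\in W$ has dimension $2$. If
$Q(J)\ne0$, either eigenspace determines $J$ up to a scalar. The map
$y\mapsto L_y:=\ker y$ is the Klein correspondence between $\cQ$ and the totally
isotropic lines of $\PP(V)=\PP^3$.
\item[(W2)] If $\omega(x,x')=0$, then
$x\wedge x':v\mapsto\omega(x,v)x'-\omega(x',v)x$ is a singular vector of $W$
killing $x$ and $x'$, and $B(J,x\wedge x')=\omega(x,Jx')$. In particular
$J\perp y$ if and only if $JL_y\subseteq L_y$. The lines of $\cQ$ are the spaces
$[x]=\{y\in W:yx=0\}$, whose Pl\"ucker coordinates are quadratic in $x$. If $x$ is
an eigenvector of $J$ then $J\perp[x]$, and otherwise $x\wedge Jx$ spans
$[x]\cap J^\perp$.
\item[(W3)] The map $J\wedge J'\mapsto\omega(Jx,J'x)$ identifies $\bigwedge^2W$
with the space of quadratic forms in $x$. For $0\ne H\in W$, the forms killed by
the vector field $x\mapsto Hx$ are those in $H\wedge W$, that is, the linear
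functions of $x\wedge Hx$. Each other eigenspace of this vector field consists of
the quadratic forms on $V/\ell$, for an eigenspace $\ell$ of a nonsingular $H$.
\end{enumerate}

Fix an ovoid $O$, whose points we represent by rational vectors. Let
\[
 X=\{z\in\PP^3:\omega(z,z^{(q)})=0\}.
\]
This is a smooth surface of degree $q+1$. The lines $L_y$ with $y\in O$ lie on
$X$, are pairwise disjoint, and cover the rational points of $\PP^3$. Let $D$ be
their sum. By adjunction, $\cO_X(D)$ has degree $1-q$ on each of them. For a
power $r$ of $p$, let $\cN_r$ be the bundle on $\PP^3$ with fibre
$(z^{(r)})^\perp/\langle z^{(r)}\rangle$ at $z$. It is a Frobenius pull-back of
the null correlation bundle $\cN_1$, so $c_1(\cN_r)=0$ and $c_2(\cN_r)=r^2$.

\begin{Lemma}\label{lem:subbundle}
There is a rational line subbundle $\cM\cong\cO_X(1)(-D)$ of $\cN_q|_X$ whose
fibre at $z\in L_y$ is $L_y/\langle z^{(q)}\rangle$, for all $y\in O$. It is the
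Frobenius pull-back of a subbundle of $\cN_{q/p}|_X$.
\end{Lemma}

\begin{proof}
On $X$ the vector $z$ is a section of $\cN_q(1)$, vanishing transversally at the
rational points and nowhere else. If $\mathcal I$ is the ideal sheaf of those
points, we have the Koszul sequence
\[
 0\longrightarrow\cO_X(-1)\xrightarrow{\ z\ }\cN_q|_X
 \xrightarrow{\ \omega(z,\cdot)\ }\mathcal I(1)\longrightarrow0 .
\]
The canonical section $\beta$ of $\cO_X(D)$ lies in $\mathcal I(D)$. We shall
lift it to a section $u$ of $\cN_q|_X(-1)(D)$.

Let $L$ be a component of $D$. The bundle $L/\langle z^{(q)}\rangle$ has degree
$q$ on $L$, so it gives a trivial subbundle $\mathcal L$ of $\cN_q(-1)(D)|_L$.
Every local lift of $\beta$ restricts to a section of $\mathcal L$. Its value at
a rational point does not depend on the lift, and is nonzero because $\beta$
vanishes there only to first order. These $q+1$ values depend on $L$ alone, and
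are permuted transitively by a subgroup $\SL(2,q)$ of the stabiliser of $L$ in
$\Sp(4,q)$. That group is perfect and so acts trivially on $H^0(\mathcal L)$.
Hence they are the values of one nonzero section $u_L$ of $\mathcal L$.

We can therefore choose local lifts restricting to $u_L$ on each $L$. Their
differences form a cocycle in $\cO_X(-2)$, and $H^1(\cO_X(-2))=0$. This gives a
global lift $u$, which may be taken rational. It vanishes nowhere, and we let
$\cM$ be the subbundle it spans.

Let $\nabla$ be the canonical connection of the Frobenius pull-back $\cN_q$. By
Cartier descent \cite[Theorem 5.1]{Katz}, a subbundle preserved by $\nabla$ is a
pull-back, so it remains to show that
\[
 \theta=\omega(u,\nabla u)\in H^0\bigl(\Omega^1_X(-2)(2D)\bigr)
\]
is zero. Near $L$, take a local basis of $\cN_1$ whose first vector spans
$L/\langle z\rangle$ along $L$, and write $u=(u_1,u_2)$ in the pulled-back basis.
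If $u_2$ has order $j<q$ along $L$, its leading term is a nonzero global section
of $\cO_L(j(q-1)-2q)$. So $u_2$ has order at least $3$, and
$\theta=u_1\,du_2-u_2\,du_1$ has order at least $2$. Thus
$\theta\in H^0(\Omega^1_X(-2))=0$.
\end{proof}

We need Schwarzenberger's inequality, which is valid in every characteristic
\cite[\S3]{Hartshorne}: a rank two bundle $\cV$ on $\PP^3$ with $c_1^2>4c_2$ is
not semistable, that is, $H^0(\cV(a))\ne0$ for some $a<-c_1/2$.

\begin{Proposition}\label{prop:J}
Suppose that $O$ is not an elliptic quadric. Then $q=rs$ with $r,s\ge p$, and
there is a rational, primitive, homogeneous polynomial map $J:V\to W$ of degree
$d\le4r/(s-2)$, with nonzero differential, such that
\begin{equation}
 B(J(z),y^{(r)})=0\qquad(y\in O,\ z\in L_y).
 \label{eq:J}
\end{equation}
Moreover, $z\mapsto z^{(r)}\wedge J(z)z^{(r)}$ extends to a morphism
$\Phi:X\to\cQ$.
\end{Proposition}

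\begin{proof}
Let $r$ be least such that $\cM$ is the pull-back of a subbundle $\cM_r$ of
$\cN_r|_X$, and put $s=q/r\ge p$. The quotient $\cN_r|_X/\cM_r$ has degree
$(q^2-q)/s=r(q-1)$ on a plane section of $X$. Hence the kernel $\cV$ of
$\cN_r\to\cN_r|_X/\cM_r$ is a rank two bundle on $\PP^3$ with
\[
 c_1=-(q+1),\qquad c_2=r^2+r(q-1).
\]
As $s\ge5$, we have $c_1^2>4c_2$. Take the least $d$ for which $\cV(r+d)$ has a
nonzero section $P$, and choose $P$ rational. Then $r+d<(q+1)/2$, and $P$
vanishes on no surface, so
\[
 0\le c_2(\cV(r+d))=2r(r-1)-d(q+1-2r-d).
\]
Since $q+1-2r-d>r(s-2)/2$, we get $d\le4(r-1)/(s-2)$.

Lift $P$ to a polynomial vector orthogonal to $z^{(r)}$. The coordinates of
$z^{(r)}$ form a regular sequence, so $P\equiv J(z)z^{(r)}$ modulo $z^{(r)}$ for
some $J:V\to W$ of degree $d\ge0$. The degree of $P$ is less than $q+1$, so
$P|_X$ is a nonzero section of $\cM_r(r+d)$. Thus $\cM_r$ defines the morphism
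$\Phi$. On $L_y$ we have $J(z)z^{(r)}\in L_y^{(r)}$, which is \eqref{eq:J}.
Minimality of $d$ makes $J$ primitive.

If $r=1$, then $d=0$, so $O$ lies in a hyperplane and is an elliptic quadric.
Hence $r>1$. If the differential of $J$ were zero, then $P$, and with it
$\cM_r$, would be a Frobenius pull-back, contrary to the choice of $r$.
\end{proof}

For the rest of the paper $O$ is not an elliptic quadric, and $r,s,J,\Phi$ are
as above.

\section{Separating the Frobenius powers}\label{sec:digits}

We show that $q$ is a power of $s$, and that $J$ is proportional to a polynomial
of degree at most two in each of $z,z^{(s)},z^{(s^2)},\dots$. For $y\in O$, put
$y_i=y^{(s^i)}$ and $L_i=L_{y_i}$.

Suppose that $t=q/s^{n+1}$ is an integer. At \emph{level $n$} we use vector
variables $x_0,\dots,x_n,\zeta\in V$, and we put
$\Lambda_y=L_0\times\dots\times L_n\times L_{n+1}$. The \emph{special points} are
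\[
 (z,z^{(s)},\dots,z^{(s^{n+1})})\qquad(z\in\F_q^4),
\]
and each lies in some $\Lambda_y$. We say that each $x_i$ has \emph{size} $s$ and
that $\zeta$ has size $t$. Comparing monomials gives two facts.
\begin{enumerate}
\item[(S1)] A substitution $x'=x^{(m)}$ is injective on polynomials of degree
less than $m$ in $x$. The same is true when $x$ ranges over a rational subspace
$L$ and $x'$ over $L^{(m)}$.
\item[(S2)] A polynomial whose degree in each variable is less than the size of
that variable, and which vanishes at all special points, is zero.
\end{enumerate}
We also use (S2) after the substitution $x_0=\zeta^{(t)}$, when $\zeta$ has size
$ts$.

\begin{Definition}
A \emph{hyperplane map for $x_i$} is a rational, primitive, $W$-valued polynomial
$A$, homogeneous in each variable and not involving $x_i$, such that
$B(A,y_i)=0$ on $\Lambda_y$ for all $y\in O$. If $x$ is another variable, define
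$Z\in V$ by $\omega(Z,\tau)=\omega(Ax_i,(\partial_\tau A)x_i)$, where
$\partial_\tau$ differentiates in $x$ along $\tau\in V$. Euler's identity gives
$\omega(Z,x)=0$, and we put
\[
 \eta_x(A)=x\wedge Z .
\]
\end{Definition}

Thus $\eta_x(A)$ has degree $2$ in $x_i$, and twice the degree of $A$ in every
other variable.

\begin{Lemma}\label{lem:eta}
If $d_xA\ne0$, then $\eta_x(A)\ne0$. If $x$ ranges over $L_j$ on $\Lambda_y$, then
$\eta_x(A)$ is a multiple of $y_j$ on $\Lambda_y$.
\end{Lemma}

\begin{proof}
In coordinates $(P_1,P_2)$ for $Ax_i\in x_i^\perp/\langle x_i\rangle$, the form
$\Theta=\omega(Z,dx)$ is $P_1\,dP_2-P_2\,dP_1$, so $\Theta\wedge d\Theta=0$. If
$\eta_x(A)=0$, then $\Theta$ is a multiple of $\alpha=\omega(x,dx)$. As
$\alpha\wedge d\alpha\ne0$, this forces $\Theta=0$. By (W3) every
$\partial_\tau A$ is then proportional to $A$, and hence is zero since $A$ is
primitive.

On $\Lambda_y$, and for $\tau\in L_j$, both $A$ and $\partial_\tau A$ preserve
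$L_i$. Hence $Z\in L_j^\perp=L_j$.
\end{proof}

\begin{Lemma}\label{lem:division}
Let $\eta\ne0$ be a polynomial with values in $[x]$, and let $H$ be a primitive
$W$-valued polynomial with $d_xH=0$ and $B(\eta,H)=0$. Then $\eta$ is a polynomial
multiple of $x\wedge Hx$. Every polynomial $H'$ with $d_xH'=0$ and $B(\eta,H')=0$
is a polynomial multiple of $H$.
\end{Lemma}

\begin{proof}
Suppose that an irreducible polynomial $f$ divides $x\wedge Hx$. In the function
field of $f=0$ we have $H\ne0$ and $Hx=\nu x$, with $\nu^2=Q(H)$. The vectors
$\tau$ with $\partial_\tau f=0$ form a space of dimension at least $3$ over this
field. They give derivations of it which kill $H$, and therefore $\nu$. So
$H\tau=\nu\tau$ for all of them, contradicting (W1). Hence $x\wedge Hx$ is
primitive, and the first claim follows from (W2).

For the second, we have $\omega(Hx,H'x)=0$. Differentiating twice gives
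$\omega(H\tau,H'\tau)=0$ for all $\tau$, and (W3) applies.
\end{proof}

Write $f^\circ$ for the polynomial obtained from $f$ by raising its coefficients
to the $s$th power. The bound $p\ge47$ is needed for the next result, through the
inequality $40<s-4$.

\begin{Proposition}\label{prop:separate}
We have $q=s^h$ with $h\ge2$. At level $h-1$ there is a hyperplane map
$J_0(x_1,\dots,x_{h-1})$ for $x_0$, of degree $1$ or $2$ in each of
$x_1,\dots,x_{h-1}$, such that $J_0(z,z^{(s)},\dots,z^{(s^{h-2})})$ is a nonzero
multiple of $J^\circ(z)$.
\end{Proposition}

\begin{proof}
We construct, by induction on the level $n$, hyperplane maps $A$ for $x_0$ and $C$
for $x_n$, of degrees $a$ and $c$ in $\zeta$, such that:
\begin{enumerate}
\item[(a)] $A$ has degree $1$ or $2$ in each of $x_1,\dots,x_n$, and $C$ has
degree at most $4$ in each of $x_0,\dots,x_{n-1}$;
\item[(b)] $a\le2c$ and $c\le8t/(s-4)$;
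\item[(c)] if $t>1$, then $d_\zeta A\ne0$ and $d_\zeta C\ne0$;
\item[(d)] $A(z,z^{(s)},\dots,z^{(s^n)})$ is a nonzero multiple of $J^\circ(z)$.
\end{enumerate}
At level $0$ take $A=C=J^\circ(\zeta)$. If $t=1$, then $a=c=0$ by (b), and we
finish with $J_0=A$. So suppose that $t>1$.

\smallskip\noindent\emph{Step 1: improving the degree bound.}
Put $\eta=\eta_\zeta(A)\ne0$, and let $\bar\eta$ be the result of substituting
$x_0=\zeta^{(t)}$. It is nonzero by (S1), as $2a<t$. The polynomial
\[
 C^+=C^\circ(x_1,\dots,x_n,\zeta^{(s)})
\]
is primitive and is orthogonal to $y_{n+1}$ on $\Lambda_y$. By
Lemma~\ref{lem:eta}, $B(\bar\eta,C^+)$ vanishes at all special points. Its degree
is at most $8$ in each $x_i$, and is $2t+2a+sc<ts$ in $\zeta$, so it is zero.
Lemma~\ref{lem:division} now gives $sc+2\le2t+2a\le2t+4c$. Hence
\begin{equation}
 c<\frac{2t}{s-4},\qquad a<\frac{4t}{s-4}<\frac t{10}.
 \label{eq:improved}
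\end{equation}
If $t<s$, then $t\le s/p$ and $c=0$, contrary to (c). So $t'=t/s$ is an integer.
The variables of level $n+1$ will be $x_0,\dots,x_{n+1},\zeta'$.

\smallskip\noindent\emph{Step 2: the new map $C'$.}
Write $\eta=\sum_\mu\zeta^\mu\eta_\mu(x_0,\dots,x_n,\zeta^{(s)})$, where the
exponents in each monomial $\zeta^\mu$ are less than $s$, and replace
$\zeta^{(s)}$ by $\zeta'$. After the substitution $x_0=\zeta'^{(t')}$ all the
$\eta_\mu$ are orthogonal to $C^+$, so their $5\times5$ minors become zero. These
minors have degree at most $10a/s<t'$ in $\zeta'$, and so were zero already.
Thus there is a rational, primitive, multihomogeneous
$C'(x_0,\dots,x_n,\zeta')$ orthogonal to every $\eta_\mu$. By
Lemma~\ref{lem:division} it has degree at most $2$ in $x_0$, at most $4$ in each of
$x_1,\dots,x_n$, and degree
\[
 c'\le(2a-2)/s\le8t'/(s-4)
\]
in $\zeta'$. By the same lemma and (S1), substituting $x_0=\zeta'^{(t')}$ turns
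$C'$ into a nonzero multiple of $C^\circ(x_1,\dots,x_n,\zeta')$.

This has three consequences. First, $C'$ is a hyperplane map for $x_{n+1}$, by
(S1) on $\Lambda_y$. Secondly, if $t'>1$ then $d_{\zeta'}C'\ne0$, since otherwise
the $\zeta$-derivatives of $C$ would be proportional to $C$. Thirdly, $C'$
involves $x_0$, since otherwise $c\le c'\le4c/s$ and $c=0$. As its degree in
$x_0$ is less than $p$, we have $d_{x_0}C'\ne0$.

\smallskip\noindent\emph{Step 3: the new map $A'$.}
Put $\eta'=\eta_{x_0}(C')\ne0$, and consider the substitution
\begin{equation}
 x_{n+1}=\zeta,\qquad\zeta'=\zeta^{(s)}.
 \label{eq:merge}
\end{equation}
After \eqref{eq:merge}, $B(\eta',A)$ vanishes at all special points. Its degree is
at most $10$ in each $x_i$, and is $2+2sc'+a<5a<t$ in $\zeta$, so it is zero.
Hence the coefficient vectors of $\eta'$, as a polynomial in $x_0$, have
$5\times5$ minors that vanish after \eqref{eq:merge}. These minors have degree $10$
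in $x_{n+1}$, so they are zero by (S1). We obtain a rational, primitive,
multihomogeneous $A'(x_1,\dots,x_{n+1},\zeta')$ with $B(\eta',A')=0$. By
Lemma~\ref{lem:division} it has degree at most $2$ in $x_{n+1}$ and degree
$a'\le2c'$ in $\zeta'$, and \eqref{eq:merge} turns it into a nonzero multiple of
$A$. So $A'$ is a hyperplane map for $x_0$ satisfying (d). It involves
$x_1,\dots,x_n$ because $A$ does, and it involves $x_{n+1}$ because
$d_\zeta A\ne0$.

To bound its degree in $x_i$ for $1\le i\le n$, restrict $x_i$ to a general line
with parameter $\lambda$. Two general linear combinations $f_1,f_2$ of the
coordinates of $A'$ are coprime as polynomials in $\lambda$. After
\eqref{eq:merge} their ratio has degree at most $2$ in $\lambda$, so the six
polynomials $\lambda^jf_1,\lambda^jf_2$ $(0\le j\le2)$ become linearly dependent.
The minors expressing this have degree at most $12$ in $x_{n+1}$. By (S1) the
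dependence holds before the substitution, so $f_1,f_2$ have degree at most $2$.

Finally, suppose that $t'>1$ and $d_{\zeta'}A'=0$. Put
$\eta''=\eta_{x_{n+1}}(A')\ne0$. Then $B(\eta'',C')$ has degree at most $8$ in each
$x_i$, and $2a'+c'\le40t'/(s-4)<t'$ in $\zeta'$, so it is zero by (S2). Since
$d_{\zeta'}\eta''=0$, the $\zeta'$-derivatives of $C'$ are orthogonal to $\eta''$
as well. By Lemma~\ref{lem:division} they are multiples of $C'$, hence zero,
contrary to Step~2. So $(A',C')$ satisfies (a)--(d).
\end{proof}

From now on the variables are $x=(x_0,\dots,x_{h-1})$, with indices modulo $h$,
and we write $x(z)=(z,z^{(s)},\dots,z^{(r)})$. The \emph{shift} of a polynomial $f$
is $f^+=f^\circ(x_1,\dots,x_{h-1},x_0)$, so that $f^+=f^s$ at special points. Put
\[
 J_{i+1}=J_i^+,\qquad Y_i=x_i\wedge J_ix_i .
\]
Then $J_i$ is a hyperplane map for $x_i$, and $Y_i$ is a multiple of $y_i$ on
$\Lambda_y$. The vector $Y_i$ is primitive, by the proof of
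Lemma~\ref{lem:division}, and $Y_{h-1}(x(z))$ represents $\Phi(z)$ for general
$z\in X$. By (S2), $B(\eta_{x_j}(J_i),J_j)=0$ for $i\ne j$. This says that
\begin{equation}
 \text{the point $\langle Y_i\rangle$ has zero derivative along the vector field
 $x_j\mapsto J_jx_j$.}
 \label{eq:constant}
\end{equation}
As all degrees are less than $p$, the point $\langle Y_i\rangle$ is constant while
$x_j$ moves on the line $\langle x_j,J_jx_j\rangle$. This is plainly true for
$i=j$ too.

\section{The tangent space at a point of the ovoid}\label{sec:tangent}

The aim of this section is to exclude degree $1$ in
Proposition~\ref{prop:separate}.

For $v\in W$ rational, put $\widehat v=(v,v^{(s)},\dots,v^{(r)})\in W^h$. For an
$\F_s$-subspace $U$ of rational vectors, let $\widehat U$ be the $k$-span of the
$\widehat v$ with $v\in U$. Then $\dim_k\widehat U=\dim_{\F_s}U$, and the spaces
$\widehat U$ are exactly the subspaces stable under
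$(v_i)_i\mapsto(v_{i-1}^{(s)})_i$. We use the same notation for subquotients of $W$.

Let $y$ be a rational singular vector, and fix a rational nonzero alternating form
$[\ ,\ ]$ on $L_y$. An element $u\in y^\perp/\langle y\rangle$ acts on $L_y$, and we
identify it with the binary quadratic form $u(a)=[a,ua]$. This form has
discriminant $4Q(u)$, and $u(a)=0$ if and only if $u\perp[a]$. These forms make up
the cotangent space of $\cQ$ at $y$. A tangent vector is a deformation of $L_y$,
given by the symmetric form $\delta(a,b)=\omega(b,\dot a)$ on $L_y$. We write $a^2$
for $[a,\cdot]^2$. Up to a fixed nonzero constant, $u$ pairs with $a^2$ to give
$u(a)$. The deformations in which $L_y$ continues to contain $a$ are the multiples
of $a^2$.

By (S2) there is a special point at which $\eta_{x_1}(J_0)\ne0$. In this section
$y$ is the point of $O$ for which $\Lambda_y$ contains it. At this special point
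$Y_0\ne0$, so by shifting, no $Y_i$ and no $\eta_{x_{i+1}}(J_i)$ vanishes
identically on $\Lambda_y$.

Consider the map $\Psi=(\langle Y_i\rangle)_i$ from $(\PP^3)^h$ to $\cQ^h$, at a
point $x\in\Lambda_y$ where all $Y_i\ne0$. Its differential kills the directions
along $\Lambda_y$. Since $x_i\in L_{Y_i}$, its image has dimension $2h$ and is a
complement to $\bigoplus_i\langle x_i^2\rangle$.

This image does not depend on $x$. Indeed, let $x'$ be a second such point, and
choose planes $\pi_i$ through $x_i'$ transversal to $L_i$. The map
$\xi\mapsto(L_{Y_i(\xi)}\cap\pi_i)_i$ is regular at $x$, sends $x$ to $x'$, and
preserves $\Psi$ by \eqref{eq:constant}.

The annihilator of the image is therefore $\widehat U$, for an $\F_s$-subspace $U$
of $y^\perp/\langle y\rangle$ of dimension $h$, and $u\mapsto(u_i(x_i))_i$ is a
bijection $\widehat U\to k^h$. Let $u^{[i]}\in\widehat U$ span the solutions of
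$u_j(x_j)=0$ $(j\ne i)$. The space $E_{ij}=\langle u^{[i]},u^{[j]}\rangle$ does
not depend on $x_i$ or $x_j$.

\begin{Lemma}\label{lem:components}
For general $x\in\Lambda_y$, the component $u^{[i]}_i$ is proportional to $J_i$
modulo $y_i$, every component of $u^{[i]}$ is nonzero, and $E_{ij}$ projects
injectively to its $i$th component and to its $j$th component.
\end{Lemma}

\begin{proof}
If only $x_j$ is varied, the resulting tangent vector $(\delta_l)_l$ has
$\delta_l\in\langle x_l^2\rangle$ for $l\ne j$. Taking $j=i$, we see that
$u^{[i]}_i$ annihilates the plane of possible $\delta_i$, as does $J_i$. Taking
$j=i+1$, we can arrange that $\delta_i\ne0$, because $\eta_{x_{i+1}}(J_i)\ne0$. As
$u^{[i]}_i(x_i)\ne0$, it follows that $u^{[i]}_{i+1}\ne0$.

Suppose that $u^{[i]}_j\ne0$ for some $j\ne i$. This form vanishes at $x_j$ and
$u^{[j]}_j$ does not, so $E_{ij}$ projects injectively to its $j$th component.
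Consequently the vectors $u^{[i]}$ span $E_{ij}$ as $x_j$ varies. Since
$u^{[j]}_{j+1}\ne0$, we get $u^{[i]}_{j+1}\ne0$, and induction finishes the proof.
\end{proof}

\begin{Lemma}\label{lem:roots}
Let $I$ be the number of pairs consisting of a one-dimensional $\F_s$-subspace
$\langle u\rangle$ of $U$ and a rational point of $\PP(L_y)$ at which $u$
vanishes. Then $I<r$.
\end{Lemma}

\begin{proof}
For $z\in L_y$ write $\prod_{u\in U}(T-u(z))=T^q+c(z)T^r+\cdots$. This polynomial
is $\F_s$-linear in $T$, and $c$ is a binary form of degree $2(q-r)$. We claim
that $c$ is nonzero and vanishes at every rational point.

Choose $n(z)\in V$, linear in $z^{(q)}$, with $\omega(a,n(z))=[z^{(q)},a]$ for
$a\in L_y$. It is tangent to $X$ at $z$. For general $z$, the derivative of
$\Psi(x(z))$ along $n(z)$ has the form
\[
 \delta_0=\frac{(z^{(q)})^2}{[z^{(q)},z]}+\tau_0z^2,\qquad
 \delta_i=\tau_i\,(z^{(s^i)})^2\quad(1\le i<h).
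\]
Absorbing nonzero constants into the $\tau_i$, we obtain
\begin{equation}
 u_0(z^{(q)})+[z^{(q)},z]\sum_i\tau_i\,u_i(z^{(s^i)})=0\qquad(u\in\widehat U).
 \label{eq:tangent}
\end{equation}
Applied to the elements of $U$, this gives $c(z)=[z^{(q)},z]\,\tau_{h-1}$. But
$\delta_{h-1}$ is the derivative of the morphism $\Phi$, so $\tau_{h-1}$ has no
poles. Hence $c$ vanishes at the rational points. If $c=0$, then
\eqref{eq:tangent} gives $u_0^{[h-1]}(z^{(q)})=0$ at $x=x(z)$. By Cramer's rule
we may take $u^{[h-1]}$ quadratic in each $x_j$ with $j\ne h-1$. Then (S1) gives
$u^{[h-1]}_0=0$, contrary to Lemma~\ref{lem:components}. This proves the claim.

Let $a$ be a rational point at which $U_a=\{u\in U:u(a)=0\}$ has dimension
$w\ge1$. Write $U=U_a\oplus U'$ and $R(T)=\prod_{u\in U'}(T-u(z))$. Our polynomial
is $\prod_{u\in U_a}(R(T)-R(u(z)))$, and each $R(u(z))$ here vanishes at $a$.
Comparing coefficients of $T^r$ gives $c=c_1^{s^w}+c_2$, where $c_1$ is a
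coefficient of $R$ (zero if $w=h$) and $c_2$ has order at least $s^w-s^{w-1}$ at
$a$. Since $c(a)=0$, the order of $c$ at $a$ is at least
\[
 s^w-s^{w-1}\ge1+(s-2)\frac{s^w-1}{s-1}.
\]
Summing over all rational points gives $q+1+(s-2)I\le2(q-r)$, so $I<r$.
\end{proof}

Let $Q_i$ be the quadratic form $u\mapsto Q(u_i)$ on $\widehat U$.

\begin{Lemma}\label{lem:rank}
The rank of $Q_i$ equals the dimension of the $\F_q$-span of $U$, and is $2$ or
$3$. If two of the $Q_i$ are proportional, then $h=2$.
\end{Lemma}

\begin{proof}
The span has dimension at least $2$ by Lemma~\ref{lem:components}. If it were a
degenerate $2$-space, all elements of $U$ would share a rational root, and
$I\ge(q-1)/(s-1)>r$.

Suppose that $Q_i$ and $Q_j$ are proportional, with $i\ne j$. If they have rank
$2$, the $i$th and $j$th projections of $\widehat U$ have the same kernel, of
codimension $2$. For general $x$, the conditions $u_i(x_i)=u_j(x_j)=0$ then force
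$u_i=0$. If there were a third index $l$, we would have $u^{[l]}_i=0$. So $h=2$.

If they have rank $3$, then a multiple of $Q$ maps $U$ into a proper subfield
$\F_m\supseteq\F_s$ of $\F_q$. By polarising, $U$ lies in a $3$-dimensional
quadratic space over $\F_m$ whose scalar extension is $y^\perp/\langle y\rangle$.
Hence $q=m^2$ or $q=m^3$. In the first case every element of $U$ is orthogonal to
a singular point defined over $\F_q$, so again $I>r$. In the second, $U$ is the
whole space over $\F_m$, and its conic gives $I\ge(m+1)(m^2-1)/(s-1)>r$. Both
contradict Lemma~\ref{lem:roots}.
\end{proof}

The following consequence of Kummer theory will be used twice.

\begin{Lemma}\label{lem:kummer}
Let $F_0,\dots,F_{h-1}$ be nonzero quadratic forms, and $\ell$ a nonzero linear
form, on a $k$-space $E$. Suppose that $F_0$ has rank at least $2$, and that
$F_0/\ell^2$ is a square in a purely transcendental extension of
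$k(\PP(E))(\sqrt{F_j/\ell^2}:j\ne0)$. Then every irreducible factor of $F_0$
divides some $F_j$ with $j\ne0$.
\end{Lemma}

\begin{proof}
The product of $F_0$ with some of the other $F_j$ is a square, while $F_0$ is
squarefree.
\end{proof}

\begin{Proposition}\label{prop:quadratic}
For $i\ne j$, the degree of $J_i$ in $x_j$ is exactly $2$.
\end{Proposition}

\begin{proof}
Suppose that it is $1$. By Lemma~\ref{lem:components}, the map
$x_j\mapsto u^{[i]}$ from $\PP(L_j)$ to $\PP(E_{ij})$ has degree at most $1$. This
map picks out, in the pencil of $j$th components of $E_{ij}$, the form vanishing
at $x_j$. So the pencil has a common root. By Lemma~\ref{lem:rank}, the $Q_l$ must
then have rank $3$, and so $h\ge3$.

The common root is unique, so it is defined over the function field of
$\prod_l\PP(L_l)$. Hence $Q(u^{[j]}_j)$ is a square in that field. Now the map
$(x_l)_{l\ne j}\mapsto u^{[j]}\in\PP(\widehat U)$ is generically finite, because
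$x_l$ is a root of the nonzero form $u^{[j]}_l$. It is therefore dominant, and the
corresponding field extension is obtained by adjoining square roots of the $Q_l$
with $l\ne j$. By Lemma~\ref{lem:kummer}, $Q_j$ is proportional to another $Q_l$,
contradicting Lemma~\ref{lem:rank}.
\end{proof}

\section{A linear set}\label{sec:linear}

Put $Y=(Y_0,\dots,Y_{h-1})$. This is a polynomial with values in $W^h$, of degree
$2$ in each $x_i$. We first vary two of the variables.

\begin{Lemma}\label{lem:two}
Let $i\ne j$.
\begin{enumerate}
\item[(a)] Every coordinate of $Y$ is a linear combination of the coordinates of
$Y_j$ over the field $k(x_l:l\ne j)$.
\item[(b)] The coordinates of $Y$ span a space of dimension at most $7$ over the
field $k(x_l:l\ne i,j)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Work over the algebraic closure of $k(x_l:l\ne i,j)$, and write $x=x_j$, $w=x_i$,
$A(x)=J_i$ and $A'(w)=J_j$. These are primitive quadratic maps. Their base loci
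have codimension at least $2$, so they miss a general totally isotropic line. For
$v\in W$, let $\sigma(v)\in\bigwedge^2W$ be the quadratic form $B(A(x),v)$, and
define $\sigma'$ from $A'$ in the same way.

The pairs $(x,w)$ with $A(x)\perp[w]$ have codimension $2$. So for general $w$ the
space $\sigma([w])$ has a basis of two coprime forms $f_1,f_2$. It is spanned by the
coordinates of $Y_i$, so by \eqref{eq:constant} the vector field $x\mapsto A'(w)x$
kills $f_1/f_2$. Therefore $f_1,f_2$ lie in one eigenspace of this vector field.
If the eigenvalue were nonzero, then by (W3) and (W1) the radical of $\sigma(v)$,
for general $v\in[w]$, would determine $\langle A'(w)\rangle$. Then
$\langle A'\rangle$ would be constant on the general line $L_v$, on which it is a
quadratic map without base points. So the eigenvalue is zero, and
\begin{equation}
 \sigma([w])\subseteq A'(w)\wedge W\qquad\text{whenever }A'(w)\ne0.
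 \label{eq:pencil}
\end{equation}
Since $i$ was arbitrary, this proves (a).

By \eqref{eq:pencil}, $\sigma(v)$ is decomposable for singular $v$, and so
$\sigma(v)\wedge\sigma(v)=Q(v)\xi$ for a constant $\xi$. For general singular $v$,
the map $A'$ sends $L_v$ with degree $2$ onto the line represented by $\sigma(v)$.
Take distinct points $w,w'$ of $L_v$ with the same image. Then
$\sigma([w]+[w'])\subseteq A'(w)\wedge W$, and $[w]+[w']$ contains nonsingular
vectors. Hence $\xi=0$.

A linear space of decomposable bivectors either lies in $a\wedge W$ for some $a$,
or equals $\bigwedge^2\Pi'$ for a $3$-space $\Pi'$. In the first case
\eqref{eq:pencil} would make $A'(w)$ proportional to $a$. So
$\sigma(W)=\bigwedge^2\Pi'$, and $A'$ takes its values in $\Pi'$. Symmetrically,
$\sigma'(W)=\bigwedge^2\Pi$ and $A$ takes its values in $\Pi$. As $\sigma'(W)$ has
dimension $3$, the image of $A'$ spans $\Pi'$. The closure of this image is
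irreducible and contains a projective line, so it is all of $\PP(\Pi')$.

Let $\mathcal F$ be the space of polynomials $f(x,w)$ of bidegree $(2,2)$ with
$f(\cdot,w)\in A'(w)\wedge W$ and $f(x,\cdot)\in A(x)\wedge W$ for general $x,w$.
By (a) it contains every coordinate of $Y$. The image of $f(\cdot,w)$ in
\[
 (\Pi'\wedge W)/\textstyle\bigwedge^2\Pi'=\Pi'\otimes(W/\Pi')
\]
is $A'(w)\otimes n'$, where $n'\in W/\Pi'$ is constant because $A'$ is primitive of
degree $2$. Define $n\in W/\Pi$ likewise. If $n=n'=0$, then
$f\in\sigma(W)\otimes\sigma'(W)$, so $f(\cdot,w)=\gamma(A'(w))$ for a linear map
$\gamma:\Pi'\to\bigwedge^2\Pi'$. This map satisfies $\gamma(a)\wedge a=0$ for all
$a\in\Pi'$, and such maps form a space of dimension $3$. Therefore
$\dim\mathcal F\le2+2+3=7$.
\end{proof}

\begin{Proposition}\label{prop:linear}
The values of $Y$ span $\widehat{\cU}$, for an $\F_s$-subspace $\cU$ of rational
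vectors of $W$ of dimension $3h+1$. For $x\in(\PP^3)^h$, we have $Y(x)\ne0$ if and
only if $\widehat{\cU}\cap\bigoplus_i[x_i]$ has dimension $1$.
\end{Proposition}

\begin{proof}
Over $k(x)$, let $S_i$ be the span of the coefficient vectors of $Y$ as a
polynomial in $x_i$, and let $S_{ij}$ be the corresponding span for $(x_i,x_j)$. By
Lemma~\ref{lem:two}(a), the $i$th projection maps $S_i$ isomorphically onto the
$4$-space $J_i^\perp$. For $j\ne i$, the $i$th projection of $S_j$ lies in $[x_i]$.
Hence $S_i\cap S_j=\langle Y\rangle$, and Lemma~\ref{lem:two}(b) gives
$S_{ij}=S_i+S_j$.

It follows that $\sum_iS_i$, which has dimension at most $3h+1$, is closed under
all partial derivatives. It contains all iterated derivatives of $Y$, and hence,
as $p>2$, all the constant coefficient vectors of $Y$. So it is spanned by the
values of $Y$. It maps onto $\bigoplus_iW/[x_i]$ with $Y$ in the kernel, so its
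dimension is exactly $3h+1$. Since $Y_{i+1}=Y_i^+$, the span of the values has the
form $\widehat{\cU}$.

Cramer's rule, applied to $\widehat{\cU}\to\bigoplus_iW/[x_i]$, gives a kernel
vector which is linear in the Pl\"ucker coordinates of each $[x_i]$, and which
vanishes exactly where the kernel has dimension greater than $1$. It has the same
degrees as the primitive vector $Y$, so it is a constant multiple of $Y$.
\end{proof}

In the remainder of this section all vectors and subspaces are rational. Let $\cT$
be the orthogonal complement of $\cU$ with respect to $\Tr_{\F_q/\F_s}\circ B$, so
that $\dim_{\F_s}\cT=2h-1$. The \emph{weight} of a subspace is the
$\F_s$-dimension of its intersection with $\cU$. The line $[z]$ has weight
\begin{equation}
 1+\dim_{\F_s}(\cT\cap[z]^\perp),
 \label{eq:weight}
\end{equation}
and this is $1$ exactly when $Y(x(z))\ne0$.

\begin{Definition}
A point $v$ of $Q(4,q)$ is \emph{good} if it has weight $1$ and
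$\cT\cap\langle v\rangle=0$. In that case $\cT\cap v^\perp$ has dimension $h$ and
embeds in $v^\perp/\langle v\rangle$. We denote its image by $U(v)$.
\end{Definition}

\begin{Proposition}\label{prop:good}
Every line of weight $1$ contains a good point. Every good point $v$ belongs to
$O$, and $Q(u)$ is a nonsquare for all nonzero $u\in U(v)$.
\end{Proposition}

\begin{proof}
If $[z]$ has weight $1$, then $Y_0(x(z))$ is a nonzero vector of $\cU$ spanning the
point of $O$ on $[z]$. This point is good by \eqref{eq:weight}.

Let $v$ be good. A line $[z]$ through $v$ has weight $1$ unless $z$ is a root of a
nonzero element of $U(v)$. There are at most $2(q-1)/(s-1)<q+1$ such roots. So $v$
lies on a line of weight $1$, and therefore $v\in O$.

Suppose that a line through $v$ has weight $n\ge2$. A theorem of De Beule and Van
de Voorde \cite{DeBeuleVandeVoorde} states that an $\F_s$-linear set of rank
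$n\le h$ in $\PG(1,s^h)$ with a point of weight $1$ has at least $s^{n-1}+1$ points.
The same bound is trivial in the only other possible case, $n=h+1$. If the line
has $N_1$ points of weight $1$ and $N_2$ of greater weight, then
\[
 N_1+N_2\ge s^{n-1}+1,\qquad N_1+(s+1)N_2\le\frac{s^n-1}{s-1},
\]
and so $N_1>s^{n-1}-s^{n-2}$. By \eqref{eq:weight}, fewer than $2s^{n-2}$ points of
the line meet $\cT$. Hence the line has at least two good points, which is absurd
because both lie in $O$. So no nonzero element of $U(v)$ has a rational root.
\end{proof}

The point $y$ of Section~\ref{sec:tangent} is good, and we scale it so that
$y\in\cU$. On $\Lambda_y$ the vector $Y$ is a multiple of $\widehat y$, and
$\widehat{\cT}$ annihilates the derivatives of $Y$. Thus the space $U$ of that
section is $U(y)$.

\section{The proof of Theorem \ref{maintheorem}}

For each $i$, Cramer's rule gives a polynomial $t^{[i]}(x)\in\widehat{\cT}$ with
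$t^{[i]}_j\perp[x_j]$ for all $j\ne i$. It is quadratic in each $x_j$ with $j\ne i$,
does not involve $x_i$, and vanishes exactly where these $2h-2$ conditions are
dependent. If $v$ is good and $x\in\Lambda_v$, then $t^{[i]}$ lies in
$\widehat{U(v)}$. In particular, for general $x\in\Lambda_y$ it is a nonzero
multiple of $u^{[i]}$. Put
\[
 \mathsf A=Q(t^{[0]}_0),\qquad
 \mathsf B=B(t^{[0]}_0,t^{[h-1]}_0),\qquad
 \mathsf C=Q(t^{[h-1]}_0).
\]

By Lemma~\ref{lem:components}, the points $u^{[i]}$ and $u^{[j]}$ run independently
over $\PP(E_{ij})$ as $x_j$ and $x_i$ vary. Since $Q$ vanishes on no $2$-space of
binary quadratic forms, it follows that $\mathsf B$ and all the
$Q(t^{[i]}_j)$ are nonzero polynomials.

\begin{Lemma}\label{lem:hermite}
At every special point, either $\mathsf{AC}=0$ or
$\mathsf B^2/\mathsf{AC}\in\F_s$.
\end{Lemma}

\begin{proof}
Let the point be $x(z)$ with $z\ne0$. If $[z]$ has weight greater than $1$, take
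$0\ne t\in\cT\cap[z]^\perp$. Both $t^{[0]}$ and $t^{[h-1]}$ are multiples of
$\widehat t$, so $\mathsf B^2=4\mathsf{AC}$.

Otherwise $[z]$ contains a good point $v$, and $u\mapsto u(z)$ is a bijection
$U(v)\to\F_q$. We claim that $u\mapsto Q(u)/u(z)$ is a bijection
$U(v)\setminus\{0\}\to\F_q^\ast$. (This is the derivation of flocks of Bader,
Lunardon and Thas \cite{BLT}, in a special case.) Take an affine coordinate $T$ on
$\PP(L_v)$ with $z$ at infinity, and complete the square:
$u=g(T+\alpha)^2-Q(u)/g$, where $g=u(z)$. If $Q(u)/g=Q(u')/g'$, then $gg'$ is a
square, and $u-u'$ has discriminant $4gg'(\alpha-\alpha')^2$. By
Proposition~\ref{prop:good} this forces $u=u'$, proving the claim. As $s<q$, we
deduce that
\begin{equation}
 \sum_{u\in U(v)\setminus\{0\}}\bigl(Q(u)/u(z)\bigr)^{s-1}=0 .
 \label{eq:hermite}
\end{equation}

Write $u=\sum_jg^{s^j}e_j$, where $g=u(z)$. Then $t^{[j]}_0$ is a multiple of $e_j$
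modulo $v$. Expand $Q(u)^{s-1}$ as a form of degree $2s-2$ in the $g_j=g^{s^j}$. A
monomial $\prod g_j^{m_j}$ contributes to \eqref{eq:hermite} only if
$\sum m_js^j\equiv s-1\pmod{q-1}$. By uniqueness of base $s$ expansions some
$m_j$ is at least $s$, and a single carry must produce $(s-1,0,\dots,0)$. So the
only such monomial is $g_0^{s-2}g_{h-1}^s$.

Thus the coefficient of $T^s$ in $Q(e_0+Te_{h-1})^{s-1}$ is zero. Suppose that
$\mathsf{AC}\ne0$. Then $Q(e_0+Te_{h-1})$ is a quadratic with nonzero roots
$\lambda,\mu$. Since $(T-\lambda)^{s-1}=\sum_j\lambda^jT^{s-1-j}$, we obtain
\[
 \sum_{j=0}^{s-2}\lambda^j\mu^{s-2-j}=0 .
\]
Hence $\lambda^{s-1}=\mu^{s-1}$, and
$\mathsf B^2/\mathsf{AC}=2+\lambda/\mu+\mu/\lambda$ lies in $\F_s$.
\end{proof}

We now write $Q_i$ also for the form $t\mapsto Q(t_i)$ on $\widehat{\cT}$. Its rank
is that of $Q$ on the $\F_q$-span of $\cT$, and is at least $2$ by
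Lemma~\ref{lem:rank}.

\begin{Proposition}\label{prop:shared}
On $\widehat{\cT}$, every irreducible factor of $Q_i$ divides some $Q_j$ with
$j\ne i$.
\end{Proposition}

\begin{proof}
The polynomial $(\mathsf B^2)^+\mathsf{AC}-\mathsf B^2(\mathsf{AC})^+$ has degree at
most $16$ in each variable, so it is zero by Lemma~\ref{lem:hermite} and (S2).
Thus $K=\mathsf B^2/\mathsf{AC}$ is invariant under the shift. Now $x_0$ is an
eigenvector of $t^{[h-1]}_0$, and $\mathsf C$ is the square of the eigenvalue. So
$K$ and $\mathsf A$ have the same irreducible factors of odd multiplicity. None of
these involves $x_0$, and by invariance none involves any $x_i$. Hence
$\mathsf A$ is a square.

Consider the map $(x_j)_{j\ne0}\mapsto t^{[0]}$ from $(\PP^3)^{h-1}$ to
$\PP(\widehat{\cT})=\PP^{2h-2}$. The point $x_j$ lies on one of the two eigenlines
of $t^{[0]}_j$, so the general fibre has dimension at most $h-1$ and the map is
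dominant. The function field of the source is generated over that of the target by
square roots of the $Q_j$ $(j\ne0)$, which select the eigenlines, and by one
coordinate on each eigenline. These $h-1$ coordinates are algebraically
independent, by dimension. Lemma~\ref{lem:kummer} gives the result for $i=0$, and
the shift gives it for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
We continue to suppose that $O$ is not an elliptic quadric. Let $\Pi$ be the
$\F_q$-span of $\cT$.

Suppose first that $Q|_\Pi$ has rank at least $3$. Then the $Q_i$ are irreducible,
so two of them are proportional. Restricting to $\widehat{U(y)}$ and applying
Lemma~\ref{lem:rank}, we find that $h=2$. Thus $\Pi$ is a nondegenerate $3$-space,
a multiple of $Q$ makes $\cT$ a quadratic space over $\F_s$, and
$\cU=\lambda\cT\oplus\Pi^\perp$ for some $\lambda\in\F_q^\ast$. Take a nonzero
singular $t\in\cT$ and a nonsingular $\xi\in\lambda\cT\cap t^\perp$. There is
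$\xi'\in\Pi^\perp$ with $Q(\xi')=-Q(\xi)$. The point $v=\xi+\xi'$ is good, but
$U(v)$ contains the singular vector $t$. This contradicts
Proposition~\ref{prop:good}.

So $Q|_\Pi$ has rank $2$. By Proposition~\ref{prop:shared}, the $2h$ linear factors
of the $Q_i$ span a space of dimension at most $h$. Their common kernel therefore
has dimension at least $h-1$. In other words, $\cT$ meets the radical of $\Pi$ in
$\F_s$-dimension at least $h-1\ge1$. This radical is a singular point
$\langle e\rangle$, because $Q$ has rank $1$ on the orthogonal complement of a line
of $\cQ$. It follows that $\F_qe\subseteq\cU$, and that $B(\cU,e)$ has
$\F_s$-dimension at most $1$.

The good point $y$ is not orthogonal to $e$, since all lines through $y$ have
weight $1$. Normalise $B(y,e)=1$, and let $W_3$ be the space of rational vectors
in $\langle y,e\rangle^\perp$. Then
\[
 \cU=\F_sy\oplus S\oplus\F_qe,
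\]
where $S\subseteq W_3$ has order $q^2$ and is the trace-orthogonal complement in
$W_3$ of $U=\cT\cap W_3=U(y)$. The $q^2$ points $y+\xi-Q(\xi)e$ with $\xi\in S$ are
good, so they lie in $O$. They cover all lines not through $e$, and so the
remaining point of $O$ is $e$.

The group $U$ has order $q$, spans a nondegenerate $2$-space, and $Q$ takes only
nonsquare values on $U\setminus\{0\}$. Blokhuis \cite{Blokhuis} proved that a set of
$q$ elements of $\F_{q^2}$ which contains $0$ and $1$, and in which all differences
are squares, is $\F_q$. If the span of $U$ were anisotropic, we could identify it
with $\F_{q^2}$ and $Q$ with the norm, and $U$ would span only a $1$-space. So the
span is hyperbolic.

Choose coordinates $(a,b,c)$ on $W_3$ with $Q=c^2-ab$, such that $U$ lies in
$c=0$. Then $U=\{(a,f(a),0):a\in\F_q\}$ for an additive map $f$, and the
quotients $f(a)/a$ all have the same quadratic character. Carlitz \cite{Carlitz}
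proved that a map of $\F_q$ fixing $0$ and $1$, all of whose difference quotients
are nonzero squares, is an automorphism. So $f$ is a scalar multiple of an
automorphism. Taking the trace-orthogonal complement gives
\[
 S=\{(a,ma^\sigma,c):a,c\in\F_q\}
\]
for some $m\in\F_q^\ast$ and some automorphism $\sigma$. No other point of $O$ is
collinear with $y$, so $Q$ has no zero on $S\setminus\{0\}$, and $m$ is a
nonsquare. Therefore $O$ is the ovoid \eqref{eq:kantor}.
\end{proof}

\begin{Remark}
Some condition on $p$ is necessary, because of the further ovoids in
characteristic $3$. We have not settled the twelve primes $5\le p\le43$.
Section~\ref{sec:bundle} is valid for all $p\ge5$, and for $q=p$ it gives another
proof of the theorem of Ball, Govaerts and Storme. The obstacle for these primes
lies in the degree estimates of Propositions~\ref{prop:separate}
and~\ref{prop:shared}.
\end{Remark}

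\end{document}
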